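# On the return probability of random walks on Sol lattices and Baumslag–Solitar groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symmetric, finitely supported random walks on groups $M\rtimes\mathbb Z$ in which $\mathbb Z$ acts hyperbolically on the abelian group $M$. This class contains the lattices of Sol, the solvable Baumslag–Solitar groups and the lamplighter groups. For every such walk we prove, up to parity, the local limit theorem
$$\mu^{*n}(g)\sim C\,n^{1/6}\exp\Big(-\tfrac32(\pi\sigma h)^{2/3}n^{1/3}\Big).$$
Here $\sigma^2$ is the variance of the projected walk on $\mathbb Z$ and $h$ is the entropy of the action. We also determine the behavior of the spectral measure at its edge. The proof treats the projected walk as a random environment. The quenched Fourier transform is governed by two exponential functionals of this environment, and each of them acts as a hard wall whose position we find up to $o(1)$. As an application we count trivial words in $BS(1,q)$.

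**Key words.** Local limit theorem, solvable groups, random environment, exponential functionals, Lifshitz tails, cogrowth.

**A.M.S. Classification.** 60B15, 60G50, 60K37, 20F69, 47B80.

## 1 Introduction

Let $\mu$ be a symmetric probability measure on a group $\Gamma$, with finite generating support. A local limit theorem is an asymptotic equivalent of $\mu^{*n}(g)$ as $n\to\infty$. Such theorems are known for groups of polynomial growth (Alexopoulos [2]) and for hyperbolic groups (Gouëzel [10]).

Much less is known for amenable groups of exponential growth. The basic examples are the lattices $\mathbb Z^2\rtimes\mathbb Z$ of Sol and the groups $BS(1,q)=\langle a,t\mid tat^{-1}=a^q\rangle$. On these groups,
$$e^{-c_1n^{1/3}}\le\mu^{*2n}(\mathrm{id})\le e^{-c_2n^{1/3}}.$$
The upper bound is due to Varopoulos [19], see also [11]. The lower bound is due to Alexopoulos [1] for polycyclic groups, and [7, 17] cover $BS(1,q)$. Bendikov, Pittet and Sauer [6] give the corresponding bounds on the spectral measure. These results do not identify the constant in the exponent. For $BS(1,q)$ the finer behavior has been studied numerically [9].

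The sharper results concern lamplighter groups with specially chosen steps. For those steps the return probability is an explicit function of the range of the projected walk. Pittet and Saloff-Coste [16] found the constant in the exponent. Revelle [18] obtained the equivalent $c\,n^{1/6}e^{-c'n^{1/3}}$ for one generating set of $\mathbb Z_2\wr\mathbb Z$, and Bartholdi and Woess [5] treated Diestel–Leader graphs. To our knowledge, neither an equivalent nor the limit of $n^{-1/3}\log\mu^{*2n}(\mathrm{id})$ was known for any walk on a Sol lattice or on $BS(1,q)$.

We prove the local limit theorem for all these groups and all $\mu$ (Theorem 2). It follows from a description of the spectral measure near its edge (Theorem 4). For the other groups $\mathbb Z^d\rtimes\mathbb Z$ of exponential growth, we determine the return probability up to a power of $n$ (Proposition 3).

The heuristic (1) below is modeled on the work of Bansaye, Pardo and Smadi [4] on branching processes with catastrophes. They condition on the environment $K$ and compute a quenched transform exactly. The survival probability then takes the form
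$$\mathbb E\Big[F\Big(\int_0^te^{-\beta K_s}ds\Big)\Big],\qquad F(x)\sim Cx^{-1/\beta},$$
and its rate of decay is dictated by the minimum of $K$. A related one-sided problem underlies the local limit theorem on the real affine group [12].

In our setting the environment is the projection $K$ of the walk on $\mathbb Z$. Given $K$, the other coordinate is a sum of independent terms, so its Fourier transform is explicit. For a Sol lattice, a Gaussian approximation of this transform suggests that $\mu^{*n}(\mathrm{id})$ is comparable to
$$\mathbb E\Big[\Big(\sum_{j\le n}e^{2hK_j}\Big)^{-1/2}\Big(\sum_{j\le n}e^{-2hK_j}\Big)^{-1/2};\,K_n=0\Big].\tag{1}$$
There are now two functionals. One penalizes the maximum of $K$ and the other its minimum, and together they confine $K$ to a window of width about $n^{1/3}$.

Formula (1) is only a guide. The confined walk spends a bounded time near its extremes, where the Gaussian approximation fails. Moreover, moving one end of the window by a single site changes the answer by a constant factor. We therefore keep the exact transform. For each of the two functionals we solve a one-sided equation, which gives the position of an equivalent hard wall.

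Several other ingredients are borrowed. The Fourier decomposition into operators on $\ell^2(\mathbb Z)$ is standard, see [14] for $BS(1,q)$ and [13] for lamplighters. The picture of rare wells is that of Lifshitz tails, whose periodic amplitudes in binary chains were described by Nieuwenhuizen and Luck [15]. The position of a wall is a scattering length. We also use the ground state substitution, the IMS formula [8] and the ratio argument of Avez [3]. All the statements that we need are proved below.

Section 2 defines the groups and gives the quenched formula. Section 3 contains the results on the return probability. Section 4 proves the key theorem on the spectral measure, and Section 5 gives applications. Three technical lemmas are postponed to Section 6.

## 2 Random walks on abelian-by-cyclic groups

Let $A$ be an automorphism of a countable abelian group $M$. The group $\Gamma=M\rtimes_A\mathbb Z$ has the product
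$$(m,k)(m',k')=(m+A^km',k+k').$$
Throughout, $\mu$ is a symmetric probability measure whose support is finite and generates $\Gamma$. Put
$$p(k)=\sum_m\mu(m,k),\qquad\sigma^2=\sum_kk^2p(k),\qquad r=\max\{k:p(k)>0\}.$$
The period $\mathsf d$ of the walk is $2$ if all its closed paths have even length, and $1$ otherwise.

Let $X$ be the compact dual group of $M$, written additively, with Haar probability $d\theta$. We write $\chi_\theta$ for the character $\theta\in X$ and define $T$ by $\chi_{T\theta}=\chi_\theta\circ A$. An automorphism is a *contraction* if its iterates eventually send any compact set into any neighborhood of $0$. Our hyperbolicity assumption is the following.

**(H)** There are second countable locally compact abelian groups $U$ and $S$, each with an automorphism also denoted by $T$, and a continuous surjective homomorphism $(u,s)\mapsto[u,s]$ from $U\times S$ to $X$, such that:

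- the kernel $\Lambda$ is discrete and $T[u,s]=[Tu,Ts]$;
- $T^{-1}$ is a contraction of $U$ and $T$ is a contraction of $S$;
- $T$ multiplies the Haar measure of $U$ by $e^h$, with $h>0$.

We normalize the Haar measures of $U$ and $S$, denoted by $\mathrm{vol}$, so that $[\cdot,\cdot]$ locally preserves measure. Since $T$ preserves $d\theta$, it multiplies the Haar measure of $S$ by $e^{-h}$. Examples are given in Section 5.

If the steps $(m_j,k_j)$ are independent with law $\mu$, the walk at time $n$ is $(Y_n,K_n)$, where
$$K_n=\sum_{j=1}^nk_j,\qquad Y_n=\sum_{j=1}^nA^{K_{j-1}}m_j.$$
For $\theta\in X$ and $x,y\in\mathbb Z$, set
$$P_\theta(x,y)=\sum_m\mu(m,y-x)\,\chi_{T^x\theta}(m).$$

**Proposition 1.** *The matrix $P_\theta$ is Hermitian, $|P_\theta(x,y)|\le p(y-x)$, and $P_{T\theta}(x,y)=P_\theta(x+1,y+1)$. Moreover,*
$$\mathbb E\big[\chi_\theta(Y_n)\,\big|\,K\big]=\prod_{j=1}^n\frac{P_\theta(K_{j-1},K_j)}{p(k_j)},\qquad\mu^{*n}(\mathrm{id})=\int_XP_\theta^n(0,0)\,d\theta.\tag{2}$$

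*Proof.* The Hermitian property follows from the symmetry of $\mu$ and from $(m,k)^{-1}=(-A^{-k}m,-k)$. The next two properties are immediate. Given $K$, the $m_j$ are independent with laws $\mu(\cdot,k_j)/p(k_j)$, which gives the first formula. Averaging it on $\{K_n=0\}$ gives $P_\theta^n(0,0)$. Finally, $\int\chi_\theta(Y_n)d\theta=\mathbf 1_{\{Y_n=0\}}$. ∎

Let $P$ be the Markov operator $Pf(x)=\sum_y\mu(y)f(xy)$ on $\ell^2(\Gamma)$. Its spectral measures $\nu_g(B)=\langle\delta_{\mathrm{id}},\mathbf 1_B(P)\delta_g\rangle$ satisfy $\mu^{*n}(g)=\int t^n\nu_g(dt)$. We define
$$\mathcal N(\lambda)=\nu_{\mathrm{id}}([1-\lambda,1]),\qquad\lambda(\ell)=\frac{\pi^2\sigma^2}{2\ell^2}.$$

Below, $c$ and $C$ are positive constants that depend only on $\Gamma$, $\mu$ and the choice of neighborhoods made in Section 4. They may change from line to line. The norm $\|\cdot\|$ is that of $\ell^2$, and intervals of sites are intervals of integers.

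## 3 Speed of decay of the return probability

Set
$$\kappa=\tfrac32(\pi\sigma h)^{2/3},\qquad\ell_n=\Big(\frac{\pi^2\sigma^2n}h\Big)^{1/3},$$
so that $\kappa n^{1/3}=\frac32h\ell_n$.

### 3.1 The hyperbolic case

**Theorem 2.** *Assume (H). There is $C_\mu\in(0,\infty)$ such that, for every $g\in\Gamma$,*
$$\mu^{*n}(g)\sim\mathsf d\,C_\mu\,n^{1/6}e^{-\kappa n^{1/3}}\qquad\text{as }n\to\infty.$$
*If $\mathsf d=2$, then $n$ is restricted to the parity of the paths from $\mathrm{id}$ to $g$.*

*Proof.* We use Theorem 4, which is proved in the next section. Let $J_n=\int_{[0,1]}t^n\nu_{\mathrm{id}}(dt)$. Fubini's theorem and the change of variable $\lambda=\lambda(\ell)$ give
$$J_n=\int_0^1n(1-\lambda)^{n-1}\mathcal N(\lambda)\,d\lambda=\int_{\pi\sigma/\sqrt2}^\infty h\Big(\frac{\ell_n}\ell\Big)^3(1-\lambda(\ell))^{n-1}\mathcal N(\lambda(\ell))\,d\ell.\tag{3}$$
Theorem 4 implies $\mathcal N(\lambda(\ell))\le Ce^{-h\ell}$. The function $h\ell+n\lambda(\ell)$ is convex, and for $|\ell-\ell_n|\le\ell_n^{3/5}$,
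$$h\ell+n\lambda(\ell)=\frac32h\ell_n+\frac{3h}{2\ell_n}(\ell-\ell_n)^2+o(1).$$
By convexity, the other values of $\ell$ contribute $O(e^{-3h\ell_n/2-c\ell_n^{1/5}})$ to (3).

In the central range, $\ell_n/\ell\to1$ and $(1-\lambda(\ell))^{n-1}\sim e^{-n\lambda(\ell)}$ uniformly. Insert the two bounds of Theorem 4, which involve a periodic function $\Pi$. The Gaussian weight has width of order $\sqrt{\ell_n}\to\infty$, so it replaces $\Pi$ by its mean. Letting $n\to\infty$ and then $\varepsilon\to0$, we obtain
$$J_n\sim C_\mu n^{1/6}e^{-\kappa n^{1/3}},\qquad C_\mu=\sqrt{\frac{2\pi h}3}\,\Big(\frac{\pi^2\sigma^2}h\Big)^{1/6}\int_0^1\Pi(\ell)\,d\ell.\tag{4}$$

In particular $J_{n+1}\sim J_n$. By Lemma 11(a),
$$\Big|\int_{[0,1]}t^n\nu_g(dt)-J_n\Big|\le C_g(J_n-J_{n+1})=o(J_n).$$
Lemma 11(b) shows that the negative part of the spectrum contributes $O(e^{-cn})$ if $\mathsf d=1$, and doubles the result if $\mathsf d=2$. ∎

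### 3.2 Beyond the hyperbolic case

Eigenvalues of modulus one affect the return probability by at most a power of $n$.

**Proposition 3.** *Let $M=\mathbb Z^d$ and let $A\in GL_d(\mathbb Z)$ have eigenvalues $z_1,\dots,z_d$. Assume that $h=\sum_i\max(\log|z_i|,0)>0$. Then, for all large even $n$,*
$$n^{-C}e^{-\kappa n^{1/3}}\le\mu^{*n}(\mathrm{id})\le Cn^{1/6}e^{-\kappa n^{1/3}}.$$

*Proof.* It suffices to show that, for large $\ell$,
$$\ell^{-C}e^{-h\ell}\le\mathcal N(\lambda(\ell))\le Ce^{-h\ell}.\tag{5}$$
Indeed, the upper bound then follows from (3) and Lemma 11(b). The lower bound follows from $\mu^{*n}(\mathrm{id})\ge(1-\lambda(\ell_n))^n\mathcal N(\lambda(\ell_n))$.

We use the notation and the reduction to condition (C) from Section 4, together with Lemmas 5 and 10. None of these relies on (H). Here $X=\mathbb R^d/\mathbb Z^d$. Write $\mathbb R^d=U\oplus U'$, where $U$ is the expanding subspace of $T$ and $U'$ is the invariant complement. Let $W$ be the image in $X$ of a small ball.

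If the sites $0,\dots,R$ are good, then $\theta$ has a lift $v$ such that $v,Tv,\dots,T^Rv$ stay in that ball. This event has measure at most $Ce^{-hR}$, since $T^Rv$ has a bounded $U$ component and $v$ has a bounded $U'$ component. Take $R=\lfloor\ell-b_0-1\rfloor$. For a finite interval $I$, let $Z$ be the set of $x\in I$ such that $x,\dots,x+R$ are good. Lemma 5, applied to $Z\cup I^c$, shows that $H_\theta^I$ has at most $|Z|$ eigenvalues in $[0,\lambda(\ell)]$. Lemma 10 with $D=D'=\lceil\ell^2\rceil$ gives the upper bound in (5).

The powers of $T$ grow at most polynomially on $U'$. Hence the set of $v$ with $|T^xv|\le R^{-3}$ for $0\le x\le R$ has volume at least $R^{-C}e^{-hR}$. On this set, the function $f(x)=\sin(\pi x/R)\mathbf 1_{[0,R]}(x)$ satisfies
$$\mathcal E_\theta(f)\le\frac{\sigma^2}2\sum_x(f(x+1)-f(x))^2+CR^{-3}\|f\|^2\le\big(\lambda(R)+CR^{-3}\big)\|f\|^2.$$
This is at most $\lambda(\ell)\|f\|^2$ if $R=\lceil\ell\rceil+C'$ with $C'$ a large integer. Lemma 10 gives the lower bound in (5). ∎

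## 4 The spectral measure near its edge

**Theorem 4.** *Assume (H). There is a $1$-periodic function $\Pi$, bounded away from $0$ and $\infty$, such that $G(\ell)=e^{-h\ell}\Pi(\ell)$ is non-increasing and the following holds. For every $\varepsilon>0$ and all large $\ell$,*
$$(1-\varepsilon)\,G(\ell+\varepsilon)\le\mathcal N(\lambda(\ell))\le(1+\varepsilon)\,G(\ell-\varepsilon).$$

The proof has four steps. We first show that small eigenvalues require a long stay of the orbit of $\theta$ near $0$ (Lemma 5). We then locate the wall at each end of such a stay (Lemma 6) and compute the eigenvalue between two walls (Lemma 7). The last step counts these eigenvalues.

We may assume the following.

**(C)** $p(1)>0$, and the elements $A^jm$ with $j\in\mathbb Z$ and $\mu(m,0)>0$ generate $M$.

Indeed, (C) holds for $\mu'=((\delta_{\mathrm{id}}+\mu)/2)^{*i}$ when $i$ is large. Passing from $\mu$ to $\mu'$ transforms the spectral variable by the increasing map $\lambda\mapsto1-(1-\lambda/2)^i$ and multiplies $\sigma^2$ by $i/2$. It therefore changes the parameter $\ell$ by $O(1/\ell)$, which does not affect Theorem 4 or (5).

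Put $H_\theta=1-P_\theta$, and let $H_\theta^I$ be its restriction to $\ell^2(I)$. For finitely supported $f$, let $\mathcal E_\theta(f)=\langle f,H_\theta f\rangle$. The free operator $H_0$ has symbol
$$\Psi(\xi)=\sum_kp(k)(1-\cos k\xi)=\tfrac12\sigma^2\xi^2+O(\xi^4).$$
Define
$$V(\theta)=p(0)-P_\theta(0,0)=\sum_m\mu(m,0)(1-\operatorname{Re}\chi_\theta(m))\ge0.$$
Bounding the off-diagonal entries of $P_\theta$ by $p$ gives
$$\mathcal E_\theta(f)\ge\mathcal E_0(|f|)+\sum_xV(T^x\theta)|f(x)|^2.\tag{6}$$
For real, finitely supported $\eta$ and any $f$, expanding both sides gives the IMS formula
$$\mathcal E_\theta(\eta f)=\operatorname{Re}\langle\eta^2f,H_\theta f\rangle+\frac12\sum_{x,y}(\eta(x)-\eta(y))^2\operatorname{Re}\big[\overline{f(x)}P_\theta(x,y)f(y)\big].\tag{7}$$

Fix a closed neighborhood $W$ of $0$ in $X$. Under (H) we take the one provided by Lemma 9. A site $x$ is *good* if $T^x\theta\in W$ and *bad* otherwise. A *well* is a maximal interval of good sites.

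By (C), only $\theta=0$ satisfies $V(T^j\theta)=0$ for all $j$. By compactness there is an integer $J$ such that
$$\text{every bad site is within distance }J\text{ of a site }x'\text{ with }V(T^{x'}\theta)\ge c.\tag{8}$$

### 4.1 A lower bound on the energy

**Lemma 5.** *There is a constant $b_0$ with the following property. Let $\theta\in X$, $R\ge1$ and $Z\subset\mathbb Z$. Assume that every interval of good sites that avoids $Z$ has at most $R$ sites. Then every finitely supported $f$ that vanishes on $Z$ satisfies*
$$\mathcal E_\theta(f)\ge\lambda(R+b_0)\|f\|^2.$$

*Proof.* Let $B$ be the union of $Z$ and the bad sites. Then $\delta(x)=\operatorname{dist}(x,B)\le(R+1)/2$. For a constant $b\ge1$ to be chosen, put
$$\xi=\frac\pi{R+1+2b+2r},\qquad\psi(x)=\sin\big(\xi(b+\delta(x))\big).$$
Note that $\xi(b+\delta(x)+r)\le\pi/2$ for all $x$.

Suppose that $\delta(x)\ge r$, and that a nearest point of $B$ lies to the left of $x$, the other case being symmetric. For $|y-x|\le r$ we have $\psi(y)\le\sin(\xi(b+\delta(x)+y-x))$. Since $p$ is symmetric, $H_0\psi(x)\ge\Psi(\xi)\psi(x)$.

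If $\delta(x)<r$, we use $H_0\psi(x)\ge-\xi r$, $\psi(x)\ge2\xi b/\pi$ and $\Psi(\xi)\le C/b^2$. In both cases,
$$\frac{H_0\psi(x)}{\psi(x)}\ge\Psi(\xi)-\frac{C_1}b\mathbf 1_{\{\delta(x)<r\}}.$$

Write $|f|=\psi w$. The ground state substitution reads
$$\mathcal E_0(|f|)=\sum_x\frac{H_0\psi(x)}{\psi(x)}|f(x)|^2+\mathcal D,\qquad\mathcal D=\frac12\sum_{x,y}p(y-x)\psi(x)\psi(y)(w(x)-w(y))^2.$$

Let $\delta(x)<r$. By (8), there is $x'$ with $|x'-x|\le r+J$ such that $f(x')=0$ or $V(T^{x'}\theta)\ge c$. Between $x$ and $x'$, the function $\psi$ lies between $2\xi b/\pi$ and $\xi(b+2r+J)$. The ratio of these bounds is bounded uniformly in $b$. Write $w(x)$ as $w(x')$ plus nearest-neighbor increments, use $p(1)>0$, and sum over $x$. This gives
$$\sum_{\delta(x)<r}|f(x)|^2\le C_2\Big(\mathcal D+\sum_xV(T^x\theta)|f(x)|^2\Big),$$
where $C_2$, like $C_1$, does not depend on $b$.

If $b\ge C_1C_2$, then (6) yields $\mathcal E_\theta(f)\ge\Psi(\xi)\|f\|^2$. Taking $b$ large also ensures $\Psi(\xi)\ge\lambda(\pi/\xi+1)$. The lemma follows with $b_0=2b+2r+2$. ∎

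### 4.2 The position of one wall

Assume (H) from now on. Lemma 9 provides sets $D_U\subset U$ and $D_S\subset S$ of finite positive volume, such that $[0,R]$ is a well exactly when
$$\theta=[T^{-R}u,s],\qquad u\in D_U,\quad s\in D_S.\tag{9}$$
The right end of the well is governed by $u$ and the left end by $s$. These two variables correspond to the two functionals in (1).

**Lemma 6.** *For almost every $u\in D_U$, there are $a_+(u)\in\mathbb R$ and a solution $\phi_+$ of $H_{[u,0]}\phi_+=0$, both measurable in $u$, such that*
$$\rho_+(x):=\phi_+(x)-(a_+(u)-x)\mathbf 1_{\{x\le0\}}$$
*belongs to $\ell^2(\mathbb Z)$. Uniformly in $u$, we have $|a_+(u)|\le C$ and $|\rho_+(x)|\le Ce^{-c|x|}$ for $x\le0$.*

*Likewise, for almost every $s\in D_S$, there are $a_-(s)\in\mathbb R$ and a solution $\phi_-$ of $H_{[0,s]}\phi_-=0$ such that*
$$\rho_-(x):=\phi_-(x)-(a_-(s)+x)\mathbf 1_{\{x\ge0\}}$$
*belongs to $\ell^2(\mathbb Z)$, with the same bounds for $x\ge0$.*

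*Proof.* The reflection $x\mapsto-x$ exchanges $T$ with $T^{-1}$ and $U$ with $S$, so we only prove the first statement. Write $H$ and $\mathcal E$ for the objects attached to $[u,0]$.

*Construction.* The site $1$ is bad by Lemma 9(a). Hence (6), (8) and the Cauchy–Schwarz inequality give, for finitely supported $f$,
$$|f(x)|^2\le C(1+|x|)\,\mathcal E(f).\tag{10}$$
Let $\phi_0(x)=\max(-x,0)$ and $\gamma=H\phi_0$. Since $H_0$ annihilates affine functions, Lemma 9(c) gives $|\gamma(x)|\le Ce^{-c|x|}$ on $\mathbb Z$.

By (10), the restriction of $H$ to $[-n,n]$ is invertible. Let $v_n$ be supported in $[-n,n]$ and solve $Hv_n=-\gamma$ there. Then
$$\mathcal E(v_n)=-\langle v_n,\gamma\rangle\le C\mathcal E(v_n)^{1/2},$$
so $\mathcal E(v_n)\le C$. For $n'>n$ we have $\mathcal E(v_{n'}-v_n)=\mathcal E(v_{n'})-\mathcal E(v_n)$. By (10), $v_n$ therefore converges pointwise to a function $v$ with $|v(x)|\le C(1+|x|)^{1/2}$. Put $\phi=\phi_0+v$, so that $H\phi=0$.

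*Behavior at $-\infty$.* The function $H_0\phi=(H_0-H)\phi$ is polynomially bounded, and is $O(e^{-c|x|})$ for $x\le0$. We have $\Psi(\xi)=(2-2\cos\xi)Q(\xi)$, where $Q$ is a trigonometric polynomial with $Q\ge p(1)>0$. The Fourier coefficients of $1/Q$ thus decay exponentially.

Convolving with them shows that the second difference of $\phi$ is $O(e^{-c|x|})$ for $x\le0$. Hence $\phi(x)=a+a'x+O(e^{-c|x|})$ there. The bound on $v$ forces $a'=-1$, and taking $x=0$ gives $|a|\le C$.

*Behavior at $+\infty$.* By Lemma 9(b) and the Borel–Cantelli lemma, for almost every $u$ and all large $j$, every interval of good sites in $[0,2^{j+2}]$ has at most $j^2$ sites.

Let $M_j=\sum_{2^j\le x<2^{j+1}}|\phi(x)|^2$. Take $\eta$ equal to $1$ on $[2^j,2^{j+1}]$, supported in $[3\cdot2^{j-2},3\cdot2^j]$, with Lipschitz constant $2^{2-j}$. Lemma 5 and (7) give, for large $j$,
$$M_j\le Cj^4\,\mathcal E(\eta\phi)\le Cj^44^{-j}(M_{j-1}+M_j+M_{j+1}).$$
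We start from $M_j\le C4^j$ and use this inequality twice. This yields $M_j\le Cj^84^{-j}$ for large $j$, so $\phi$ is square summable at $+\infty$.

*The number $a$ is real.* Since $P_{[u,0]}\phi=\phi$, the sum $\sum_{x\ge-n}\overline{\phi(x)}\,(P_{[u,0]}\phi)(x)$ is real. Its part with both indices at least $-n$ is real as well. Therefore
$$0=\operatorname{Im}\sum_{y<-n\le x}\overline{\phi(x)}P_{[u,0]}(x,y)\phi(y)=\sum_{y<-n\le x}p(y-x)(y-x)\operatorname{Im}a+o(1)$$
as $n\to\infty$. The last sum equals $-\frac12\sigma^2\operatorname{Im}a$, so $\operatorname{Im}a=0$. We set $a_+(u)=a$ and $\phi_+=\phi$. ∎

### 4.3 From one wall to two

Define the *effective length* of the well (9), and of its translates, by
$$L=R+a_+(u)+a_-(s).$$

**Lemma 7.** *Let $\theta$ be given by (9), where Lemma 6 applies to $u$ and $s$, and let $R\ge C$. If the finite interval $I$ contains $[-R^2,R+R^2]$, then $H_\theta^I$ has an eigenvalue within*
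$$C\big(1+\|\rho_+\|+\|\rho_-\|\big)R^{-7/2}$$
*of $\lambda(L)$.*

*Proof.* Put $\Theta=1+\|\rho_+\|+\|\rho_-\|$ and $\xi=\pi/L$. Let
$$w(x)=\xi^{-1}\sin\big(\xi(x+a_-)\big)=\xi^{-1}\sin\big(\xi(R+a_+-x)\big),$$
so that $H_0w=\Psi(\xi)w$. We use the trial function
$$f=w\mathbf 1_{[0,R]}+\rho_-+\rho_+(\cdot-R)$$
and claim that
$$\|(H_\theta-\Psi(\xi))f\|\le C\Theta R^{-2}.\tag{11}$$

By symmetry it is enough to estimate the norm on $\{x\le R/2\}$. Let $\tilde w(x)=(w(x)-x-a_-)\mathbf 1_{\{x\ge0\}}$. Then $|\tilde w(x)|\le C\xi^2(1+|x|)^3$, and on $\{x\le R\}$,
$$f=\phi_-+\tilde w+\rho_+(\cdot-R).$$
On $\{x\le R/2\}$ we may drop the last term by Lemma 6, and replace $H_\theta$ by $H_{[0,s]}$ by Lemma 9(c). The total error is at most $C\Theta e^{-cR}$. What remains is
$$-\Psi(\xi)\phi_-+(H_0-\Psi(\xi))\tilde w+(H_{[0,s]}-H_0)\tilde w.$$

The third term has norm $O(\xi^2)$ by Lemma 9(c). The second term equals $\Psi(\xi)(x+a_-)$ for $x\ge r$, vanishes for $x<-r$, and is $O(\xi^2)$ in between. So the first two terms add up to $-\Psi(\xi)\rho_-$, plus a function of norm $O(\xi^2)$. This proves (11).

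Now take $0\le\eta\le1$ equal to $1$ on $[-r,R+r]$, supported in $[-R^2,R+R^2]$, with Lipschitz constant $2R^{-2}$. The commutator $[H_\theta,\eta]f$ only involves values of $f$ outside $[0,R]$, so its norm is at most $C\Theta R^{-2}$. Hence (11) also holds for $\eta f$.

The functions $\rho_-$ and $\rho_+(\cdot-R)$ are uniformly bounded on $[0,R]$, so $\|\eta f\|\ge cR^{3/2}$. As $H_\theta^I$ is Hermitian, it has an eigenvalue within $C\Theta R^{-7/2}$ of $\Psi(\xi)=\lambda(L)+O(R^{-4})$. ∎

### 4.4 Proof of Theorem 4

Enlarge $b_0$ so that $|a_++a_-|\le b_0$, and define
$$G(\ell)=\sum_{R\in\mathbb Z}e^{-hR}\,\mathrm{vol}\{(u,s)\in D_U\times D_S:R+a_+(u)+a_-(s)\ge\ell\}.$$
This function is non-increasing and $G(\ell+1)=e^{-h}G(\ell)$. Thus $\Pi(\ell)=e^{h\ell}G(\ell)$ is periodic and bounded away from $0$ and $\infty$. Fubini's theorem gives
$$\int_0^1\Pi(\ell)\,d\ell=\frac1h\int_{D_U}e^{ha_+(u)}du\int_{D_S}e^{ha_-(s)}ds.\tag{12}$$

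In this proof, probabilities refer to $d\theta$. By Lemma 9(a), for $\ell>b_0$ the number $G(\ell)$ is the probability that a given site is the left end of a well with $L\ge\ell$.

Let $n_I(\lambda)$ be the number of eigenvalues of $H_\theta^I$ in $[0,\lambda]$, and let $\bar n_D(\lambda)=\int n_{[1,D]}(\lambda)d\theta$. Fix $\varepsilon\in(0,1)$. We shall prove that, uniformly for $\ell^3/2\le D\le2\ell^3$,
$$G(\ell+\varepsilon)-o(e^{-h\ell})\le\frac{\bar n_D(\lambda(\ell))}D\le G(\ell-\varepsilon)+o(e^{-h\ell}).\tag{13}$$
The theorem then follows from Lemma 10 with $D=\lceil\ell^3\rceil$ and $D'=\lceil\ell^2\rceil$, because $\lambda(\ell)+C\ell^{-4}=\lambda(\ell-O(1/\ell))$.

Let $I=[1,D]$ and $R_*=\lfloor\ell-b_0-1\rfloor$. A *run* is an interval of good sites that is maximal inside $I$. It is *long* if it has more than $R_*$ sites. If no run is long, Lemma 5 with $Z=I^c$ gives $n_I(\lambda(\ell))=0$.

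*There is essentially one long run.* Let $\Omega$ be the event that $I$ contains two disjoint intervals of good sites, with $R_*+1$ and $\lceil\ell/10\rceil$ sites respectively. Lemma 9(b) bounds its probability by $CD^2e^{-1.1h\ell}$. As $n_I\le D$, its contribution to $\bar n_D$ is $o(De^{-h\ell})$.

Suppose that $\Omega$ fails and that there is a long run. This run has at most $1.1\ell$ sites, and every other run has at most $\ell/10$ sites. Apply Lemma 5 with $Z$ equal to $I^c$ together with the midpoint of the long run. By the min-max principle, the second eigenvalue of $H_\theta^I$ is at least
$$\lambda(0.55\ell+b_0)\ge3\lambda(\ell).\tag{14}$$
In particular $n_I(\lambda(\ell))\le1$ outside $\Omega$.

*The long run is essentially regular.* Call a well $[x,x+R]$ *regular* if:

- $R_*\le R\le1.1\ell$;
- its distance to $I^c$ exceeds $2\ell^2$;
- its parameters satisfy $\|\rho_+\|+\|\rho_-\|\le\ell^{1/4}$.

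Consider the wells with $R\ge R_*$ and left end in $I$. By Lemma 9(a), the mean number of those that violate the first condition is $O(De^{-1.1h\ell})$. For the second condition it is $O(\ell^2e^{-h\ell})$. For the third it is $o(De^{-h\ell})$, since the norms are finite almost everywhere on $D_U\times D_S$, which has finite volume. A long run that starts at site $1$ has probability $O(e^{-h\ell})$. So the probability that some long run is not a regular well is $o(De^{-h\ell})$.

*Conclusion.* If there is a regular well, Lemma 7 provides an eigenvalue
$$\lambda(L)+O(\ell^{-13/4}).$$
Outside $\Omega$ it is the lowest one, by (14) and because $L\ge\ell-C$. Since $|\lambda(\ell\pm\varepsilon)-\lambda(\ell)|\ge c\varepsilon\ell^{-3}$, we find for large $\ell$ that
$$n_I(\lambda(\ell))=1\ \text{ if }L\ge\ell+\varepsilon,\qquad n_I(\lambda(\ell))=0\ \text{ if }L<\ell-\varepsilon.$$

The mean number of wells with left end in $I$ and $L\ge\ell-\varepsilon$ is $DG(\ell-\varepsilon)$. This proves the upper bound in (13).

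For the lower bound, note that $L\ge\ell$ forces $R\ge R_*$. The mean number of regular wells with $L\ge\ell+\varepsilon$ is therefore $DG(\ell+\varepsilon)-o(De^{-h\ell})$. This number of wells never exceeds $D$, and outside $\Omega$ it is at most $n_I(\lambda(\ell))$. This proves (13). ∎

Formulas (4) and (12) express $C_\mu$ through the positions of the two walls. If $\mu$ does not satisfy (C), the functions $a_\pm$ are those of $\mu'$.

## 5 Application to three families of groups

**Corollary 8.** *Theorems 2 and 4 hold for every symmetric measure with finite generating support on the following groups.*

*(i) $\mathbb Z^d\rtimes_A\mathbb Z$, where $A\in GL_d(\mathbb Z)$ has no eigenvalue of modulus one, with $h=\sum_i\max(\log|z_i|,0)$. This includes all lattices of Sol.*

*(ii) $BS(1,q)=\mathbb Z[1/q]\rtimes\mathbb Z$ for $q\ge2$, with $h=\log q$.*

*(iii) $F\wr\mathbb Z$ for a nontrivial finite abelian group $F$, with $h=\log|F|$.*

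*Proof.* We check (H). In (i), $X=\mathbb R^d/\mathbb Z^d$ and $T$ is the transpose of $A$. We take for $U$ and $S$ its expanding and contracting subspaces.

In (ii), $X$ is the solenoid $(\mathbb R\times\prod_{v\mid q}\mathbb Q_v)/\mathbb Z[1/q]$, where $v$ runs over primes, and $T$ is multiplication by $q$. We take $U=\mathbb R$ and $S=\prod_{v\mid q}\mathbb Q_v$.

In (iii), $X=\widehat F^{\,\mathbb Z}$ and $T$ is the shift. We take for $U$ and $S$ the two groups of one-sided formal Laurent series over $\widehat F$, and $[u,s]=u+s$. ∎

For simple random walk on $BS(1,q)$ with the generators $a^{\pm1},t^{\pm1}$, we have $\sigma^2=1/2$. The number of words of length $n$ that represent the identity is therefore asymptotic to
$$c_q\,4^n\,n^{1/6}\exp\Big(-\frac32\Big(\frac{\pi\log q}{\sqrt2}\Big)^{2/3}n^{1/3}\Big),\qquad c_q>0.$$
When $q$ is odd, $n$ must be even. For $q=2$ the constant in the exponent is approximately $2.0002$.

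Case (iii) extends the theorem of Revelle [18] to arbitrary steps. We have not treated non-symmetric measures, extensions by $\mathbb Z^k$ with $k\ge2$, or the exact power of $n$ in Proposition 3.

## 6 Auxiliary results

### 6.1 The structure of the wells

**Lemma 9.** *Under (H) there are compact neighborhoods $W_U$ and $W_S$ of $0$, with $T^{-1}W_U\subset W_U$ and $TW_S\subset W_S$, for which the following holds. Let $W$ be the image of $W_U\times W_S$ in $X$, and put*
$$D_U=W_U\setminus T^{-1}W_U,\qquad D_S=W_S\setminus TW_S.$$

*(a) For $R\ge0$, the sites $0,\dots,R$ are good if and only if $\theta=[T^{-R}u,s]$ with $(u,s)\in W_U\times W_S$. This pair is unique, and $d\theta=e^{-hR}du\,ds$. The site $R+1$ is then bad if and only if $u\in D_U$, and the site $-1$ is bad if and only if $s\in D_S$.*

*(b) For all $s\in S$ and $y,R\ge0$,*
$$\mathrm{vol}\{u\in W_U:\ y,\dots,y+R\text{ are good for }[u,s]\}\le Ce^{-hR}.$$
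*Two given disjoint intervals with $R_1$ and $R_2$ sites are both good with probability at most $Ce^{-h(R_1+R_2)}$.*

*(c) For $\theta\in X$, $u\in W_U$ and $x\le0$,*
$$|P_{\theta+[u,0]}(x,y)-P_\theta(x,y)|\le Ce^{-c|x|}.$$
*The same holds for $\theta+[0,s]$ with $s\in W_S$ and $x\ge0$.*

*Proof.* If $O$ is a compact neighborhood of $0$ in $S$, then $\bigcup_{j\ge0}T^jO$ reduces to a finite union. It is a compact neighborhood that $T$ maps into itself, and its images under high powers of $T$ are arbitrarily small. The same applies to $T^{-1}$ on $U$. Since $\Lambda$ is discrete, we can choose $\widetilde W=W_U\times W_S$ such that
$$(\widetilde W-\widetilde W)\cap\Lambda=(\widetilde W-T\widetilde W)\cap\Lambda=\{0\}.$$

(a) By this choice, each point of $W$ has a unique lift in $\widetilde W$, and the lifts at consecutive good sites form an orbit of $T$. All the claims follow, since
$$\bigcap_{x=0}^RT^{-x}\widetilde W=T^{-R}W_U\times W_S.$$

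(b) By (a), the condition means that $(T^yu,T^ys)\in\omega+(T^{-R}W_U\times W_S)$ for some $\omega\in\Lambda$. For a given $\omega$, the corresponding $u$ form a set of volume at most $Ce^{-h(y+R)}$.

For the $\omega$ that occur, the sets $\omega+\widetilde W$ are disjoint. As $W_U\subset T^yW_U$, they are contained in
$$T^y(W_U-W_U+W_U)\times(T^ys-W_S+W_S),$$
which has volume $Ce^{hy}$. So at most $Ce^{hy}$ values of $\omega$ occur, and the first claim follows.

For the second claim, translate the left interval so that it ends at $0$. It is good exactly when $\theta=[u,s]$ with $u\in W_U$ and $s\in T^{R_1-1}W_S$. Integrate the first claim over $s$.

(c) Fix $m\in M$, and let $\alpha_n$ be the supremum of $|\arg\chi_{[u,0]}(m)|$ over $u\in T^{-n}W_U$. This sequence decreases to $0$. Choose $j$ such that $2u\in W_U$ for all $u\in T^{-j}W_U$. If $\alpha_n<\pi/2$, then doubling $u$ shows that $\alpha_{n+j}\le\alpha_n/2$. So $\alpha_n$ decays exponentially. Only finitely many $m$ appear in $P_\theta$, which proves the bound. The case of $S$ is symmetric. ∎

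### 6.2 Reduction to a finite interval

**Lemma 10.** *For integers $1\le D'\le D$ and $\lambda\ge0$,*
$$\frac{\bar n_D(\lambda)}{D+r}\le\mathcal N(\lambda)\le\frac{\bar n_{D+D'}(\lambda+C/D'^2)}D.$$

*Proof.* The diagonal entries of $P_\theta^n$ and of the $n$th power of its restriction to $[1,D]$ agree at distance more than $rn$ from the ends. By (2) and the method of moments, the measures $D^{-1}d\bar n_D$ converge weakly to $d\mathcal N$ as $D\to\infty$.

The interval $[1,j(D+r)]$ contains $j$ intervals of $D$ sites that are not coupled by $H_\theta$. The min-max principle gives $\bar n_{j(D+r)}(\lambda)\ge j\bar n_D(\lambda)$. Letting $j\to\infty$ proves the lower bound, since $[0,\lambda]$ is closed.

For the upper bound, choose real functions $\eta_i$ with $\sum_i\eta_i^2=1$, each supported in $I_i=[iD+1,(i+1)D+D']$ and with Lipschitz constant $\pi/(2D')$. Summing (7) gives
$$\mathcal E_\theta(f)\ge\sum_i\mathcal E_\theta(\eta_if)-C_3D'^{-2}\|f\|^2.$$
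Let $f\ne0$ be supported in $[1,jD]$, which meets at most $j+1$ of the $I_i$. Suppose that each $\eta_if$ is orthogonal to the eigenvectors of $H_\theta^{I_i}$ with eigenvalue at most $\lambda'+C_3D'^{-2}$. Then $\mathcal E_\theta(f)>\lambda'\|f\|^2$. Hence
$$\bar n_{jD}(\lambda')\le(j+1)\,\bar n_{D+D'}(\lambda'+C_3D'^{-2}).$$
Take $\lambda'=\lambda+D'^{-2}$ and let $j\to\infty$. ∎

### 6.3 Off-diagonal terms and periodicity

**Lemma 11.** *(a) For each $g\in\Gamma$, we have $0\le\nu_{\mathrm{id}}-\nu_g\le C_g(1-t)\,\nu_{\mathrm{id}}$ as measures.*

*(b) If $\mathsf d=1$, the spectrum of $P$ avoids a neighborhood of $-1$. If $\mathsf d=2$ and $n\ge1$ has the parity of the paths from $\mathrm{id}$ to $g$, then $\mu^{*n}(g)=2\int_{(0,1]}t^n\nu_g(dt)$.*

*Proof.* For $f\in\ell^2(\Gamma)$, the symmetry of $\mu$ gives
$$\langle f,(1\mp P)f\rangle=\frac12\sum_y\mu(y)\|f\mp f(\cdot\,y)\|^2.\tag{15}$$

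(a) Let $f=\mathbf 1_B(P)\delta_{\mathrm{id}}$. This function is real, and $f(x^{-1})=f(x)$ because each $\mu^{*n}$ is symmetric. As $P$ commutes with left translations,
$$2\big(\nu_{\mathrm{id}}(B)-\nu_g(B)\big)=\|f-f(g^{-1}\cdot)\|^2=\|f-f(\cdot\,g)\|^2.$$
Write $g$ as a product of elements of the support of $\mu$. The triangle inequality and (15) bound the right side by a constant times
$$\langle f,(1-P)f\rangle=\int_B(1-t)\,\nu_{\mathrm{id}}(dt).$$

(b) If $\mathsf d=1$, there is a relation $y_1\cdots y_j=\mathrm{id}$ with $j$ odd and all $y_i$ in the support of $\mu$. Then $2f(x)$ is the alternating sum of the terms $f(xy_1\cdots y_{i-1})+f(xy_1\cdots y_i)$. By (15), $\|f\|^2\le C\langle f,(1+P)f\rangle$.

If $\mathsf d=2$, the moments of $\nu_g$ of the wrong parity vanish. So $\nu_g$ is even or odd, and the formula follows. ∎

## References

[1] G. Alexopoulos. A lower estimate for central probabilities on polycyclic groups. *Canad. J. Math.* 44 (1992).

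[2] G. Alexopoulos. Random walks on discrete groups of polynomial volume growth. *Ann. Probab.* 30 (2002).

[3] A. Avez. Limite de quotients pour des marches aléatoires sur des groupes. *C. R. Acad. Sci. Paris* 276 (1973).

[4] V. Bansaye, J. C. Pardo Millan and C. Smadi. On the extinction of continuous state branching processes with catastrophes. *Electron. J. Probab.* 18 (2013).

[5] L. Bartholdi and W. Woess. Spectral computations on lamplighter groups and Diestel–Leader graphs. *J. Fourier Anal. Appl.* 11 (2005).

[6] A. Bendikov, C. Pittet and R. Sauer. Spectral distribution and $L^2$-isoperimetric profile of Laplace operators on groups. *Math. Ann.* 354 (2012).

[7] T. Coulhon, A. Grigor'yan and C. Pittet. A geometric approach to on-diagonal heat kernel lower bounds on groups. *Ann. Inst. Fourier* 51 (2001).

[8] H. Cycon, R. Froese, W. Kirsch and B. Simon. *Schrödinger Operators*. Springer, 1987.

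[9] M. Elder and C. Rogers. Sub-dominant cogrowth behavior and the viability of deciding amenability numerically. *Exp. Math.* 28 (2019).

[10] S. Gouëzel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. *J. Amer. Math. Soc.* 27 (2014).

[11] W. Hebisch and L. Saloff-Coste. Gaussian estimates for Markov chains and random walks on groups. *Ann. Probab.* 21 (1993).

[12] É. Le Page and M. Peigné. A local limit theorem on the semi-direct product of $\mathbb R^{*+}$ and $\mathbb R^d$. *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).

[13] F. Lehner, M. Neuhauser and W. Woess. On the spectrum of lamplighter groups and percolation clusters. *Math. Ann.* 342 (2008).

[14] F. Martin and A. Valette. Markov operators on the solvable Baumslag–Solitar groups. *Experiment. Math.* 9 (2000).

[15] T. M. Nieuwenhuizen and J. M. Luck. Singular behavior of the density of states and the Lyapunov coefficient in binary random harmonic chains. *J. Stat. Phys.* 41 (1985).

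[16] C. Pittet and L. Saloff-Coste. On random walks on wreath products. *Ann. Probab.* 30 (2002).

[17] C. Pittet and L. Saloff-Coste. Random walks on finite rank solvable groups. *J. Eur. Math. Soc.* 5 (2003).

[18] D. Revelle. Heat kernel asymptotics on the lamplighter group. *Electron. Commun. Probab.* 8 (2003).

[19] N. Th. Varopoulos. Groups of superpolynomial growth. In *Harmonic Analysis (Sendai, 1990)*. Springer, 1991.
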